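\documentclass[11pt,reqno]{amsart}
\usepackage[margin=0.95in]{geometry}
\usepackage{amssymb,mathtools,enumitem}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{sketch}{\begin{proof}[Proof sketch]}{\end{proof}}
\newcommand{\claim}[2]{\par\smallskip\noindent\emph{\textbf{Claim~#1:} #2}\par}
\newcommand{\step}[2]{\par\smallskip\noindent\emph{Step~#1: #2}\ }
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\T}{\mathcal T}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\DeclareMathOperator{\inc}{in}
\DeclareMathOperator{\outc}{out}
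\DeclareMathOperator{\coker}{coker}

\begin{document}
\title{No algorithm decides whether a knot has a $0$-positive multiple}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that it is undecidable whether some positive multiple of a given knot is $0$-positive, that is, smoothly H-slice in a $4$-manifold homeomorphic to $\#^n\CP$. Our main tool converts a finite set of Wang tiles into a knot whose $m$th multiple is $0$-positive exactly when the tiles cover a union of tori of total area $m$. As additional applications, we realize every submonoid of $\Z_{\geq0}$ as the set of multiples of a single knot that are H-slice in the standard $\#^n\CP$, and we show that $8_{18}$ is not even topologically biprojectively H-slice. It follows that the decision problem is also unsolvable for the standard $\#^n\CP$, unless some $\#^n\CP$ has an exotic smooth structure.
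\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Let $Z$ be a closed oriented $4$-manifold and let $Z^\circ$ be the complement of an open ball. A knot in $\partial Z^\circ$ is \emph{H-slice} in $Z$ when it is the boundary of an embedded disk that is trivial in $H_2(Z^\circ,\partial Z^\circ)$. Cochran, Harvey, and Horn call a knot \emph{$0$-positive} if it is smoothly H-slice in a smooth manifold homeomorphic to some $\#^n\CP$~\cite{CHH13}. These knots form the positive cone of a partial order on a quotient of the concordance group. They also underlie the strategy of Manolescu and Piccirillo for finding exotic definite $4$-manifolds~\cite{MP23}.

Much work has gone into describing this cone. Signatures and the $\tau$-invariant restrict it by linear inequalities~\cite{CHH13}. For the standard $\#^n\CP$, Kjuchukova--Miller--Ray--Sakall{\i} found a further obstruction in the double branched cover~\cite{KMRS24}. Brod recently turned it into a finite test that handles every $n$ at once, and used it to classify many knots of low crossing number~\cite{Bro26}. One could hope that enough tests of this kind would at least determine which rays meet the cone. We show that they cannot. Write $mK$ for the connected sum of $m$ copies of $K$.

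\begin{introthm}\label{thm:A}
No algorithm takes a diagram of a knot $K$ and decides whether $mK$ is $0$-positive for some $m\geq1$. Moreover, the least such $m$, when there is one, is not bounded by any computable function of the crossing number of $K$.
\end{introthm}

We are not aware of an earlier undecidability theorem for a smooth concordance property of knots in $S^3$.

\begin{remark}
Theorem~\ref{thm:A} has two limitations. It concerns multiples, and we do not prove that $0$-positivity of a single knot is undecidable. It also allows any smooth structure on $\#^n\CP$; see Section~\ref{subsec:exotic}.
\end{remark}

\subsection{Tilings and multiples}
Let $d\in\{1,2\}$. A \emph{$d$-dimensional tile} $\tau$ has two colors $\inc_\delta(\tau)$ and $\outc_\delta(\tau)$ for each direction $1\leq\delta\leq d$. When $d=2$ this is a Wang tile, with colors on its west and east sides and on its south and north sides. Let $\T$ be a finite set of tiles. A \emph{configuration of size $m$} consists of a set $X$ with $m$ elements, commuting permutations $\pi_\delta$ of $X$, and a map $\tau\colon X\to\T$ such that
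\[
\outc_\delta(\tau(v))=\inc_\delta(\tau(\pi_\delta v))\qquad\text{for all $v\in X$ and all $\delta$.}
\]
Thus a configuration is a tiling of a union of circles or tori.

We call a knot \emph{topologically positive} if it is H-slice, by a locally flat disk, in some closed positive-definite topological $4$-manifold with $H_1=0$.

\begin{introthm}\label{thm:B}
There is an algorithm that assigns to each finite set $\T$ of $d$-dimensional tiles a knot $K_\T$ such that, for every $m\geq1$, the following are equivalent:
\begin{enumerate}
\item $\T$ has a configuration of size $m$;
\item $mK_\T$ is $0$-positive;
\item $mK_\T$ is topologically positive.
\end{enumerate}
When $d=1$, they are also equivalent to $mK_\T$ being smoothly H-slice in the standard $\#^n\CP$ for some $n$.
\end{introthm}

Theorem~\ref{thm:A} follows because the existence of a periodic tiling is undecidable, by a theorem of Gurevich and Koryakov~\cite{GK72}.

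A disk in a definite manifold may ordinarily kill the whole Alexander module, which makes metabelian invariants useless. We prevent this by using a module supported at roots on the unit circle, with vanishing signature function. Definiteness then forces the disk to kill exactly a Lagrangian. For $mK_\T$, a signature inequality forces this Lagrangian to pair summands of each copy of $K_\T$ with their inverses in other copies, and the pairing defines the permutations $\pi_\delta$. Conversely, each configuration prescribes a way to cancel summands, from which we build a smooth disk.

\subsection{Additional applications}
\subsubsection{The set of H-slice multiples}
The set of $m\geq0$ for which $mK$ is H-slice in some $\#^n\CP$ is closed under addition. One-dimensional tiles show that this is the only restriction.

\begin{introthm}\label{thm:C}
For every submonoid $S\subset\Z_{\geq0}$ there is a knot $K$ with the following property. If $m\in S$, then $mK$ is smoothly H-slice in the standard $\#^n\CP$ for some $n$. If $m\notin S$, then $mK$ is not topologically positive.
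\end{introthm}

For example, there is a knot $K$ such that $2K$ and $3K$ are $0$-positive but $K$ is not. So no family of real-valued additive invariants, computable or otherwise, can characterize $0$-positivity by their signs.

\subsubsection{A rationally slice knot}
A knot is \emph{biprojectively H-slice} if it and its mirror are both H-slice in some $\#^n\CP$. Brod used Donaldson's theorem to show that the rationally slice knot $8_{18}$ is not~\cite{Bro26}, answering a question of Lee~\cite{Lee24}. Our Lagrangian criterion shows that this failure is already topological.

\begin{introthm}\label{thm:D}
Neither $8_{18}$ nor its mirror is topologically positive.
\end{introthm}

\subsection{Exotic definite manifolds}\label{subsec:exotic}
If every smooth manifold homeomorphic to $\#^n\CP$ is diffeomorphic to it, then $0$-positivity is the same as H-sliceness in the standard manifolds. Theorem~\ref{thm:A} therefore has the following consequence.

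\begin{corollary}
Either no algorithm decides whether some positive multiple of a knot is H-slice in a standard $\#^n\CP$, or some $\#^n\CP$ has an exotic smooth structure.
\end{corollary}

\subsection{Earlier work}
Our obstruction uses the von Neumann $\rho$-invariants of Cochran--Orr--Teichner~\cite{COT03,COT04} and the infection formula of Cochran--Harvey--Leidy~\cite{CHL09}. Cochran--Harvey--Horn used the choice between two ribbon disks of one pattern to build knots that are H-slice in definite manifolds~\cite[\S3]{CHH13}, and our switches are modeled on their examples. Claim~1 in Section~\ref{sec:rigid} adapts MacWilliams's theorem that a linear map preserving Hamming weight is monomial~\cite{Mac62}. The cut-and-paste in Section~\ref{sec:disks} is a version, for planar surfaces, of the annulus modifications of Cochran--Davis~\cite{CD15} and Park~\cite{Par17}. De Mesmay--Rieck--Sedgwick--Tancer encoded Boolean satisfiability in links to prove NP-hardness results~\cite{MRST21}.

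\subsection{Further directions}
\begin{question}
Are the manifolds built in Section~\ref{sec:disks} for $d=2$ diffeomorphic to $\#^n\CP$?
\end{question}
\begin{question}
Is it decidable whether a single knot is $0$-positive?
\end{question}

\subsection{Conventions}
The concordance inverse of $K$ is $-K$, its zero-surgery is $M_K$, and its exterior is $E(K)$. The right-handed trefoil $T_{2,3}$ has signature $-2$. For $w\in\Z$, the knot $wT_{2,3}$ is a sum of $|w|$ trefoils, left-handed if $w<0$. We write $\Lambda=\Q[t^{\pm1}]$ and $\A(K)=H_1(M_K;\Lambda)$.

\subsection{Organization}
Section~\ref{sec:prelim} collects background. Section~\ref{sec:obstruction} proves the obstruction and Theorem~\ref{thm:D}. Section~\ref{sec:knot} defines $K_\T$. Sections~\ref{sec:rigid} and~\ref{sec:disks} prove the two nontrivial implications in Theorem~\ref{thm:B}, and Section~\ref{sec:proofs} deduces Theorems~\ref{thm:A} and~\ref{thm:C}.

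\section{Preliminaries}\label{sec:prelim}

\subsection{Twists}
Write $K\geq K'$ if $K$ and $K'$ cobound a smooth null-homologous annulus in $(S^3\times I)\#^n\CP$ for some $n$, with $K$ in the outer boundary. If $K'$ is H-slice in $Z$, then $K$ is H-slice in $Z\#^n\CP$.

Suppose a link is obtained from another by $+1$-surgery on an unknot that has linking number zero with every component. The trace of the surgery contains null-homologous annuli joining the two links. For knots this gives $K\geq K'$, and in particular $T_{2,3}\geq U$; see~\cite[\S2]{KMRS24}. The inverse move is a $-1$-surgery. It inserts a right-handed full twist, and it raises the framing of any curve by the square of that curve's linking number with the unknot.

\subsection{Sites}
Let $R$ be a knot with a Seifert surface $G$, presented as a disk with bands. We use the same letter for a band and for the class of its meridian in $\A(R)$. These classes generate $\A(R)$.

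A \emph{site on a band} is the boundary of a small disk meeting that band in a cocore. A \emph{site on two bands} is the boundary of two such disks joined by a strip disjoint from $G$. The disks of different sites are always disjoint, so the sites form an unlink. To \emph{tie} a knot $J$ at a site is to infect along it, that is, to tie the strands through its disk into $J$ with no twisting. We use three standard facts.
\begin{enumerate}[label=(S\arabic*)]
\item Tying knots at sites does not change the Alexander module, the Blanchfield form, or the signature function. A site on bands $p$ and $q$ has class $\pm p\pm q$.
\item If $J\geq J'$, then replacing $J$ by $J'$ at a site changes a knot $K$ into a knot $K'$ with $K\geq K'$. If $J$ and $J'$ are concordant, the results are concordant, for links as well as knots.
\item Suppose we \emph{cut} a band by a saddle move along its cocore. Its two halves retract out of every site disk. A site on that band alone then has no effect, and a site on that band and another becomes a site on the other band alone. Knots tied at sites on a single band add by connected sum.
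\end{enumerate}

\subsection{Von Neumann $\rho$-invariants}
Let $\Gamma=(\Q(t)/\Lambda)\rtimes\Z$. A \emph{character} of $K$ is a $\Lambda$-linear map $\chi\colon\A(K)\to\Q(t)/\Lambda$. Together with abelianization it defines a map $\pi_1(M_K)\to\Gamma$, whose $\rho$-invariant we denote by $\rho(K,\chi)$. We need the following results.
\begin{enumerate}[label=(R\arabic*)]
\item Let $V$ be a compact topological $4$-manifold with boundary $M_K$, such that $H_1(M_K)\to H_1(V)$ is an isomorphism and the map to $\Gamma$ extends over $V$. Then $\rho(K,\chi)=\sigma^{(2)}(V)-\sigma(V)$ and $|\sigma^{(2)}(V)|\leq b_2(V)$. See~\cite[Prop.~2.11 and \S5]{COT03}.
\item The invariant $\rho_0(K)=\rho(K,0)$ is the average of the signature function $\sigma_K$ over the circle, so $\rho_0(T_{2,3})=-4/3$. Moreover, $\rho(K_1\#K_2,\chi_1\oplus\chi_2)=\rho(K_1,\chi_1)+\rho(K_2,\chi_2)$. See~\cite{COT04}.
\item If $K$ is obtained from $R$ by tying knots $J_s$ at sites $\xi_s$, then
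\[
\rho(K,\chi)=\rho(R,\chi)+\sum_{\chi(\xi_s)\neq0}\rho_0(J_s).
\]
See~\cite[Lem.~2.3]{CHL09}.
\item For a fixed knot $K$, the numbers $\rho(K,\chi)$ are bounded independently of $\chi$~\cite{CG85}.
\end{enumerate}

\section{The obstruction}\label{sec:obstruction}

Suppose $K$ is topologically H-slice in a closed positive-definite manifold $Z$ with $H_1(Z)=0$ and $b_2(Z)=n$. The exterior $V$ of the disk has boundary $M_K$. It satisfies $H_1(V)=\Z$ and $b_2(V)=\sigma(V)=n$, and its Euler characteristic is $n$. Put
\[
P=\ker\bigl(\A(K)\to H_1(V;\Lambda)\bigr).
\]

\begin{proposition}\label{prop:obstruction}\leavevmode
\begin{enumerate}
\item Every character $\chi$ that vanishes on $P$ satisfies $\rho(K,\chi)\leq0$.
\item Suppose $\sigma_K$ vanishes away from the roots of $\Delta_K$. Let $\Phi\in\Lambda$ be irreducible with a root on the unit circle, and suppose that $\Phi$ annihilates the $\Phi$-primary part $\A_\Phi$ of $\A(K)$. Then $P\cap\A_\Phi$ is a Lagrangian for the Blanchfield form on $\A_\Phi$.
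\end{enumerate}
\end{proposition}

\begin{proof}
The module $\Q(t)/\Lambda$ is injective, so a character vanishing on $P$ extends to $H_1(V;\Lambda)$. The map to $\Gamma$ therefore extends over $V$, and (R1) gives (1).

For (2), note that $H_1(V;\Lambda)$ is a torsion module and $H_2(V;\Lambda)$ has rank $n$. Let $\lambda(t)$ be a Hermitian $n\times n$ matrix for the intersection form on $H_2(V;\Lambda)$ modulo torsion. Duality and universal coefficients identify the torsion submodule of $H_2(V,M_K;\Lambda)$ with the module of maps $H_1(V;\Lambda)\to\Q(t)/\Lambda$, up to conjugation. On this submodule, the boundary map to $\A(K)$ is restriction followed by the Blanchfield isomorphism. Its image is therefore $P^\perp$. The image of the whole boundary map is $P$. Hence
\[
P^\perp\subset P\qquad\text{and}\qquad P/P^\perp\cong\coker\lambda.
\]
By hypothesis, the $\Phi$-primary part of $\coker\lambda$ is $(\Lambda/\Phi)^k$ for some $k$. We must show that $k=0$.

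Let $\omega_0$ be a root of $\Phi$ on the circle. Then $\lambda(\omega_0)$ has nullity $k$, and $\det\lambda$ vanishes at $\omega_0$ to order exactly $k$. For generic $\omega$ on the circle, the signature of $\lambda(\omega)$ is $\sigma(V)+\sigma_K(\omega)=n$; see~\cite[\S3.1]{CN20}. So $\lambda$ is positive semidefinite on the whole circle.

For $v\in\ker\lambda(\omega_0)$, the nonnegative function $v^*\lambda(\omega_0e^{i\varepsilon})v$ vanishes at $\varepsilon=0$, so it is $O(\varepsilon^2)$. Choose a basis that begins with a basis of this kernel. By polarization,
\[
\lambda(\omega_0e^{i\varepsilon})=\begin{pmatrix}O(\varepsilon^2)&O(\varepsilon)\\O(\varepsilon)&O(1)\end{pmatrix},
\]
where the upper left block has size $k$. The determinant thus vanishes to order at least $2k$, so $k=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
The knot $8_{18}$ is amphichiral, so it suffices to treat one chirality, and its signature function vanishes. Its first two Alexander polynomials are $\Phi^2\cdot(t^2-3t+1)$ and $\Phi$, where $\Phi=t^2-t+1$. Hence $\A_\Phi\cong(\Lambda/\Phi)^2$. Livingston showed that the $\Phi$-primary part of its algebraic concordance class is nontrivial~\cite{Liv09}. So $\A_\Phi$ has no Lagrangian, and Proposition~\ref{prop:obstruction}(2) applies.
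\end{proof}

\section{The knot of a tile set}\label{sec:knot}

From now on, $\Phi=2t^2-3t+2$. Its roots lie on the unit circle, and $\F=\Lambda/\Phi$ is the field $\Q(\sqrt{-7})$. Fix a tile set $\T$. By adding an unused color if necessary, we assume that there are at least two colors.

\subsection{Blocks}
We use three kinds of connected summands, which we call \emph{blocks}.

The first two are the genus one knot $\beta=5_2$ and its inverse $-\beta$. We have $\A(\beta)\cong\F$. Mark a band of $\beta$ whose meridian is nonzero in this module, and mark its mirror image in $-\beta$.

The third is a \emph{switch}. Begin with the standard genus two surface with untwisted bands $a_1,b_1,a_2,b_2$. Add clasps, each between an $a$-band and a $b$-band, to realize the Seifert matrix
\[
\begin{pmatrix}0&B\\(B-I)^T&0\end{pmatrix},\qquad B=\begin{pmatrix}0&-2\\1&1\end{pmatrix},
\]
in the basis $a_1,a_2,b_1,b_2$. Cutting both $a$-bands, or both $b$-bands, gives a three-component unlink, so a switch is ribbon. Since
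\[
\det\bigl(tB-(B-I)\bigr)=\det\bigl(t(B-I)-B\bigr)=\Phi,
\]
its Alexander module is $\F\oplus\F$. The two summands are generated by the meridians of the $a$-bands and of the $b$-bands. Mark an $a$-band $x$ and a $b$-band $y$ that together form a basis.

By (R4), there is an integer $c_0\geq1$ such that $|\rho(B',\chi)-\rho_0(B')|\leq\frac43c_0$ for each of the three blocks $B'$ and all $\chi$. This constant does not depend on $\T$.

\subsection{A dominating knot}
The next lemma is where we need the summands $\CP$ in an essential way.

\begin{lemma}\label{lem:heavy}
Given $w\geq1$, one can compute a knot $J_*$ of genus $w$ with the following property. Let $L$ consist of three zero-framed parallel copies of $-wT_{2,3}$, with a local copy of $J_*$ tied into each component. Then $L$ bounds disjoint, smooth, null-homologous disks in some $(\#^n\CP)^\circ$.
\end{lemma}

\begin{proof}
Let $D_a$ be the double twist knot whose genus one surface has two unknotted bands of framing $-a$, and let $J_*=wD_a$. The components of $L$ bound disjoint surfaces. Each is the boundary sum of a genus $w$ surface for $-wT_{2,3}$ and the standard surface for $J_*$.

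Abstractly, each of these surfaces is the double of a genus $w$ surface along an arc. Doubling the band cores gives $2w$ disjoint curves that cut it into a planar surface. Each curve runs once over a band of framing $-a$, and no other curve uses that band. So the link $L'$ of all $6w$ curves is independent of $a$, and each of its framings is a constant minus $a$.

Choose crossing changes that turn $L'$ into an unlink. A crossing change of either sign can be made by a right-handed full twist on two strands, taken parallel or antiparallel as needed. Shrink the surfaces to thin neighborhoods of spines containing $L'$. Then each twist is a $-1$-surgery on an unknot disjoint from the surfaces. The twists raise the framings by amounts independent of $a$. Choose $a$ large enough that all framings are still nonpositive, and raise them to zero by further right-handed twists on single bands.

Now $L'$ is a zero-framed unlink. Surgering the surfaces along it in $B^4$ shows that their boundary is a slice link. So $L$ is obtained from a slice link by $+1$-surgeries on unknots with vanishing linking numbers, as required. A suitable $a$ can be read from a diagram of $L'$.
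\end{proof}

\subsection{The base knot}
For each direction $\delta$, let $H_\delta$ be a connected sum of copies of $\beta$. There is one copy for each color. If $d=2$, there are also two \emph{side} copies, named \emph{upper} and \emph{lower} in $H_1$, and \emph{left} and \emph{right} in $H_2$. Number all these copies consecutively, first in $H_1$ and then in $H_2$, and call the number the \emph{type}.

The blocks of $H_\delta$ are \emph{out-ports}, and the corresponding blocks of $-H_\delta$ are \emph{in-ports}. A site on a port means a site on its marked band.

For each direction $\delta$, color $c$, and tile $\tau$, we take
\begin{itemize}
\item a switch \emph{assigned} to the out-port of color $c$ in $H_\delta$, if $\outc_\delta(\tau)=c$;
\item a switch \emph{assigned} to the in-port of color $c$ in $-H_\delta$, if $\inc_\delta(\tau)\neq c$.
\end{itemize}
These switches have \emph{label} $\tau$. Let $R$ be the connected sum of all the $H_\delta$, all the $-H_\delta$, and all the switches. Then $R$ is slice, and $\A(R)$ is an $\F$-vector space with the marked bands as a basis.

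When $d=2$ we need four particular sites. Write the exterior of the unknot as $S^1\times D$. We form $R$ by replacing sets $S^1\times(\text{small disk})$ with the exteriors of the summands, so that $S^1$ becomes the meridian. Place $H_1$, $H_2$, $-H_1$, $-H_2$ at the east, north, west, and south points of a circle in $D$, and place the switches outside the circle. Glue in $-H_\delta$ by reflecting the gluing of $H_\delta$. The small disks cut the circle into four arcs, the \emph{corners}.

Fix two nearby angles $\theta,\theta'\in S^1$ away from the Seifert surface. For each side port, cut open a meridian of its marked band, and extend the two ends in parallel to the boundary of $E(\pm H_\delta)$. We obtain an arc ending at $\{\theta,\theta'\}\times\{\text{point}\}$. The point is the end of the corner on the side that the port's name indicates. We choose the arcs in $-H_\delta$ to be the mirror images of those in $H_\delta$.

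For each corner $\kappa$, two of these arcs together with $\{\theta,\theta'\}\times\kappa$ form a site. The four \emph{corner sites} lie on the following ports.
\[
\begin{array}{c|l@{\qquad}c|l}
\mathrm{NE}&\text{upper out, right out}&\mathrm{NW}&\text{upper in, left out}\\
\mathrm{SW}&\text{lower in, left in}&\mathrm{SE}&\text{lower out, right in}
\end{array}
\]

\subsection{Sites and weights}
The \emph{weight} of a site at which $J$ is tied is $-\frac34\rho_0(J)$. Except at the corners, a site of weight $w$ has $wT_{2,3}$ tied at it. A \emph{guard of weight $w$} on bands $p$ and $q$ consists of three sites: one on $p$ and one on $q$, each of weight $-w$, and a \emph{joint} site on both, of weight $w$.

Let $\nu$ be the total number of blocks of $R$ and of sites in the list below. It does not depend on the weights. Put
\[
w_0=(\nu+9)c_0,\qquad w_{k+1}=20\nu^2w_k\quad(k=0,1,2).
\]
The knot $K_\T$ is obtained from $R$ by tying knots at the following sites.
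\begin{enumerate}[label=(\alph*)]
\item On the out-port of type $i$ there is a site of weight $-(w_3+iw_2)$. On the in-port of type $i$ there is one of weight $w_3+iw_2$.
\item On each two out-ports of consecutive types in the same $H_\delta$ there is a site of weight $-w_1$. On the corresponding in-ports there is one of weight $w_1$.
\item Each switch has a guard of weight $w_3$ on its bands $x$ and $y$. Each two switches with different labels have a guard of weight $w_0$ on their bands $y$.
\item Each color out-port has a \emph{demand} site of weight $-w_0$. Each switch has a \emph{supply} site of weight $w_0$, on its band $x$ and its assigned port.
\item If $d=2$, we tie $-w_0T_{2,3}$ at the NE site. At the other three corner sites we tie the knot $J_*$ given by Lemma~\ref{lem:heavy} for $w=w_0$. These four weights are at most $2w_0$ in absolute value.
\end{enumerate}
The sites in (a) and (b) lie inside the summands $\pm H_\delta$, and those in $-H_\delta$ are the mirror images of those in $H_\delta$. A diagram of $K_\T$ can be computed from $\T$.

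\section{From disks to tilings}\label{sec:rigid}

\begin{theorem}\label{thm:rigid}
If $mK_\T$ is topologically positive, then $\T$ has a configuration of size $m$.
\end{theorem}

\begin{sketch}
Proposition~\ref{prop:obstruction} gives a half-dimensional space of characters. For each of them, the sites on which it is nonzero have nearly nonnegative total weight. We test this inequality on characters of small support, starting with the largest weights. The sites (a) and (b) pair the ports and produce permutations. The guards select at most one tile in each copy. The demand sites make adjacent colors agree, and the corner sites make the permutations commute.
\end{sketch}

\begin{proof}
Let $X$ be the set of the $m$ copies of $K_\T$. By (S1), the module $\A=\A(mK_\T)$ is an $\F$-vector space and the signature function vanishes. We regard characters as $\F$-linear maps $\A\to\F$. Let $\C$ be the space of characters that vanish on $P$. By Proposition~\ref{prop:obstruction}(2), $P$ is a Lagrangian. So $\dim\C=\frac12\dim\A$, which is the total number of in-ports and switches.

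The Blanchfield form identifies $\C$ with $P$. On the sum of the in-ports, this form is a sum of copies of a single rank one Hermitian form over an imaginary quadratic field, so it is anisotropic. Therefore
\begin{equation}\label{eq:aniso}
\text{no nonzero $\chi\in\C$ is supported on in-ports alone.}
\end{equation}

Call a site $\xi$ \emph{active} for $\chi$ if $\chi(\xi)\neq0$. Let $W(\chi)$ be the total weight of the active sites, and let $|\chi|$ be the number of blocks on which $\chi$ is nonzero. At most $\nu|\chi|$ sites are active. The values of $\rho_0$ on the blocks sum to zero, so (R2) and (R3) give
\[
\bigl|\rho(mK_\T,\chi)+\tfrac43W(\chi)\bigr|\leq\tfrac43c_0|\chi|.
\]
Proposition~\ref{prop:obstruction}(1) now yields
\begin{equation}\label{eq:main}
W(\chi)\geq-c_0|\chi|\qquad\text{for all }\chi\in\C.
\end{equation}

\claim{1}{There is a bijection between in-ports and out-ports, and a basis of $\C$, of the following form. Each matched pair of ports contributes one character, nonzero on exactly those two ports. Each switch contributes one character, nonzero on exactly one of its bands $x,y$ and on no other block.}

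Call a site \emph{leading} if its weight is at least $w_3$. There is one on each in-port, and one joint site on each switch. Call a site \emph{trailing} if its weight is at most $-w_3$. There is one on each out-port, and one on each $x$ and each $y$.

Suppose $\chi\in\C$ has $r$ active leading sites and $s$ active trailing sites. Then $|\chi|\leq r+s$, and $W(\chi)$ differs from $w_3(r-s)$ by at most $\nu^2w_2|\chi|$. By~\eqref{eq:main},
\[
w_3(s-r)\leq2\nu^2w_2(r+s)=\tfrac1{10}w_3(r+s),
\]
so $9s\leq11r$. If $r=0$, then $s=0$ and $\chi=0$. Evaluation on the leading sites is therefore injective on $\C$. By counting dimensions, it is an isomorphism.

Consider the basis of $\C$ dual to the leading sites. Each of its elements has $r=1$ and $s\leq1$. If the active leading site lies on a switch, then $\chi$ is nonzero on $x$ or on $y$, and that accounts for the only active trailing site.

If the active leading site lies on an in-port, then $s=1$ by~\eqref{eq:aniso}. A switch whose joint site is inactive has either zero or two active trailing sites. So the active trailing site lies on an out-port. Two in-ports cannot lead to the same out-port, since a combination of their characters would violate~\eqref{eq:aniso}. This proves the claim.

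We call a matched pair of ports a \emph{wire}. We say that a switch is \emph{on} if its basis character is supported on $y$, and \emph{off} if it is supported on $x$.

\claim{2}{The two ports of a wire have the same type.}

Let $\chi$ be the character of a wire whose in-port has type $i$ and whose out-port has type $i'$. Then $W(\chi)\leq w_2(i-i')+2\nu w_1$, so~\eqref{eq:main} gives $i\geq i'$. The sum of $i-i'$ over all wires is zero. Hence $i=i'$ for every wire.

\claim{3}{There are permutations $\pi_\delta$ of $X$ such that every out-port of $H_\delta$ in copy $v$ is matched with an in-port in copy $\pi_\delta v$. For every $\chi\in\C$, the sites in \textup{(a)} and \textup{(b)} contribute zero to $W(\chi)$.}

The sites in (a) cancel wire by wire. Take two in-ports of consecutive types $i,i+1$ in one summand $-H_\delta$. Let $\chi$ be a nonzero combination of their two wire characters that vanishes on the site joining these in-ports. Both coefficients are nonzero.

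The sites in (b) for the types $i-1,i$ and $i+1,i+2$, where they exist, are active exactly once at each end, so they cancel. If a site on out-ports of types $i,i+1$ were active, we would have
\[
W(\chi)\leq-w_1+8\nu w_0<-4c_0,
\]
contrary to~\eqref{eq:main}. So the two out-ports lie in one copy, and $\chi$ vanishes on the site joining them.

This gives the permutations. It also shows that the sites in (b) at the two ends of these two wires define proportional linear functions on $\C$. They are therefore active for the same characters, and they cancel.

A guard contributes zero to $W(\chi)$ whenever $\chi$ vanishes on one of its two bands. By Claim~1, this always holds for the guards of weight $w_3$. So from now on we need only count the guards of weight $w_0$ and the sites in (d) and (e).

\claim{4}{In each copy, all switches that are on have the same label.}

Otherwise, two switches that are on share a guard. A combination $\chi$ of their characters vanishes on the joint site of that guard. Every other guard contributes zero, and no other site is active. Hence $W(\chi)=-2w_0<-2c_0$, a contradiction.

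\claim{5}{For each color wire, some switch assigned to one of its two ports is on.}

Suppose all these switches are off. Each supply site on the two ports uses the band $x$ of its own switch. So we can add multiples of the switch characters to the wire character to make all of these supply sites inactive. For the resulting $\chi$, only the demand site contributes. Then $W(\chi)=-w_0$ and $|\chi|\leq\nu+2$, contrary to~\eqref{eq:main}.

Fix $v$ and $\delta$, and put $v'=\pi_\delta v$. Suppose no switch in $v'$ is on. Then for every color $c$, Claim~5 gives a switch in $v$ that is on and whose label has $\outc_\delta=c$. Since there are at least two colors, this contradicts Claim~4. So every copy has a switch that is on. Let $\tau(v)$ be the common label of those in $v$.

Now apply Claim~5 to the wire from $v$ to $v'$ of color $c=\inc_\delta(\tau(v'))$. No switch with label $\tau(v')$ is assigned to its in-port. So one with label $\tau(v)$ is assigned to its out-port, which means that $\outc_\delta(\tau(v))=\inc_\delta(\tau(v'))$.

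\claim{6}{If $d=2$, then $\pi_1$ and $\pi_2$ commute.}

Fix $v$, and put $u=\pi_1^{-1}\pi_2\pi_1v$ and $v'=\pi_2^{-1}u$. Consider four wires:
\begin{itemize}
\item the upper wire from $v$ to $\pi_1v$;
\item the left wire from $\pi_1v$ to $\pi_2\pi_1v$;
\item the lower wire from $u$ to $\pi_2\pi_1v$;
\item the right wire from $v'$ to $u$.
\end{itemize}
Consecutive wires in this list are joined by the NW site of $\pi_1v$, the SW site of $\pi_2\pi_1v$, and the SE site of $u$. Choose a combination $\chi$ of the four wire characters, with all coefficients nonzero, that vanishes on these three sites.

The only other sites that can contribute are the NE sites of $v$ and $v'$. If $v\neq v'$, both are active, and $W(\chi)=-2w_0<-8c_0$. Since $|\chi|=8$, this contradicts~\eqref{eq:main}. Hence $v=v'$, that is, $\pi_1\pi_2v=\pi_2\pi_1v$.

The permutations $\pi_\delta$ and the map $\tau$ therefore form a configuration of size $m$.
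\end{proof}

\section{From tilings to disks}\label{sec:disks}

\begin{theorem}\label{thm:disks}
If $\T$ has a configuration of size $m$, then $mK_\T$ is $0$-positive. If $d=1$, then $mK_\T$ is smoothly H-slice in a standard $\#^n\CP$.
\end{theorem}

\begin{sketch}
We first remove each switch by one of its two ribbon disks. This leaves mutually inverse summands at the two ends of each edge of the configuration, which settles the case $d=1$. When $d=2$, we cancel these summands along the edges of a torus in a $3$-ball. The four corner sites of each square then bound a planar surface in the disk exterior. We replace its neighborhood by the exterior of the disks from Lemma~\ref{lem:heavy}.
\end{sketch}

\begin{proof}
Both conclusions are preserved by connected sum, so we may assume that the permutations act transitively on $X$. Index the copies of $K_\T$ by $X$. Declare a switch in copy $v$ to be on if its label is $\tau(v)$, and off otherwise. An \emph{edge} is a pair $e=(v,\delta)$, running from $v$ to $\pi_\delta v$.

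\step{1}{remove the switches.}
Using (S2), untie the supply site of every switch that is off. Then cut both $a$-bands of every switch that is on, and both $b$-bands of every switch that is off.

Every guard has now lost at least one of its two bands. Indeed, two switches in one copy with different labels are not both on, and a switch that is off has lost its band $y$. By (S3), a guard of weight $w$ either disappears or leaves $wT_{2,3}\#(-wT_{2,3})$ tied in one band. We remove these slice knots by concordances.

The supply site of each switch that is on has become a site on its assigned port alone. No nontrivial knot is tied into a switch any longer. So each switch has become a trivial arc and two split unknots, and we cap the unknots with disks. Each switch has contributed two saddles and two caps, so the surface traced out so far is an annulus.

Consider an edge $(v,\delta)$ and a color $c$. Since $\outc_\delta(\tau(v))=\inc_\delta(\tau(\pi_\delta v))$, exactly one supply site remains on the two ports of color $c$ at the ends of this edge. If it lies on the out-port, it cancels the demand site up to concordance. If it lies on the in-port, it is the mirror image of the demand site.

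We conclude that $mK_\T\geq K'$, where $K'$ has the following description. For each edge $e$ there is a knot $H_e$, obtained from $H_\delta$ by tying knots at the sites (a), the sites (b), and the remaining demand sites. There is a summand $H_e$ at the tail of $e$ and a summand $-H_e$ at its head. Let $R'$ be the connected sum of all of these. Then $K'$ is obtained from $R'$ by tying knots at the corner sites.

If $d=1$ there are no corner sites. Then $K'=R'$ is ribbon, and we are done. Assume from now on that $d=2$.

\step{2}{cancel the summands along a torus.}
The configuration is a torus divided into squares, with vertex set $X$. Remove an open disk around each vertex to obtain a surface $\Sigma$. Embed $\Sigma$ properly in $B^3$ so that its boundary circles bound disjoint disks in $S^2$, all with the same orientation. To do this, place the torus in the interior of a ball, and drill a finger from the boundary of the ball, through the outer region, to each vertex.

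The edges give disjoint arcs $\alpha_e\subset\Sigma$. The complement in $\Sigma$ of their neighborhoods is a union of octagons, one for each square. Identify the boundary circle at $v$ with the circle used to define copy $v$. Then each octagon has four sides on $S^2$, and these are one corner of each of the four kinds.

In $S^1\times B^3$, replace $S^1\times\nu(\alpha_e)$ by $E(H_e)\times I$ for every $e$. The meridian of $H_e$ is glued to the factor $S^1$, and we use the framing of $\alpha_e$ given by $\Sigma$. The result $V_1$ has boundary $M_{R'}$ and the homology of a circle. Its fundamental group is normally generated by the meridian. Attaching a $2$-handle along the meridian therefore gives a contractible manifold $Z_1^\circ$ with boundary $S^3$. The cocore of the handle is a disk for $R'$.

For an octagon $f$, each of its four other sides runs along an edge $e$ and determines a side port of $H_e$. Let $\gamma\subset E(H_e)$ be the arc chosen for that port in Section~\ref{sec:knot}. Define $Q_f\subset V_1$ to be the union of $\{\theta,\theta'\}\times f$ with the four strips $\gamma\times I$. This is a sphere with four holes, and its boundary consists of the four corner sites of $f$.

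The surfaces $Q_f$ are disjoint. Their boundaries form an unlink in $S^3$, and $Z_1^\circ$ is a homology ball. So each $Q_f$ has relative Euler number zero. Hence it has a neighborhood $Q_f\times D^2$ that induces the zero framing on each boundary component.

\step{3}{tie in the corner knots.}
Let $L$ be the link of Lemma~\ref{lem:heavy} for $w=w_0$. Let $U$ be the exterior of its disks in $(\#^n\CP)^\circ$. The boundary of $U$ is the zero-surgery on $L$, which decomposes as
\[
\partial U=(Q\times S^1)\cup E(-w_0T_{2,3})\cup E(J_*)\cup E(J_*)\cup E(J_*).
\]
Here $Q$ is a sphere with four holes. The meridian of each knot is glued to a boundary component of $Q$, and its longitude is glued to the fiber $S^1$.

For every $f$, remove $Q_f\times D^2$ from $V_1$ and glue in a copy of $U$ along $Q_f\times S^1$. We match $E(-w_0T_{2,3})$ with the NE site. On the boundary, this operation ties the prescribed knots at the four corner sites. All of these knots are invertible, so their string orientations do not matter. We obtain a manifold $V$ with boundary $M_{K'}$.

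Attach a $2$-handle to $V$ along the meridian. This gives a smooth manifold $Z^\circ$ with boundary $S^3$, in which $K'$ bounds a disk with exterior $V$.

\step{4}{identify the manifold.}
The group $\pi_1(U)$ is normally generated by the meridians of $L$. These are glued to zero-framed push-offs of corner sites. The sites form an unlink, so their push-offs bound disks in the part of $S^3$ that was not removed. Hence each $\pi_1(U)$ maps trivially to $\pi_1(Z^\circ)$, and in particular each fiber of $Q_f\times S^1$ dies. These fibers normally generate the fundamental group of the complement of $\bigcup Q_f$ in $Z_1^\circ$. So $Z^\circ$ is simply connected.

The map $H_1(Q\times S^1)\to H_1(U)$ is onto, with kernel generated by the fiber. The same is true of the map to $H_1(Q\times D^2)$. So $H_1(V)\cong H_1(V_1)=\Z$, generated by the meridian, and the disk is null-homologous.

Each replacement raises the Euler characteristic by $n$, and there are $m$ of them. Thus $b_2(Z^\circ)=mn$. The $m$ disjoint copies of $U$ carry a positive-definite form of rank $mn$, so $Z^\circ$ is positive definite. By the theorems of Donaldson~\cite{Don83} and Freedman~\cite{Fre82}, the closed manifold $Z=Z^\circ\cup B^4$ is homeomorphic to $\#^{mn}\CP$.

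Hence $K'$ is $0$-positive. Since $mK_\T\geq K'$, so is $mK_\T$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:A}, \ref{thm:B}, and~\ref{thm:C}}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Section~\ref{sec:knot} gives the algorithm. Theorem~\ref{thm:disks} shows that (1) implies (2), and that the standard smooth structure suffices when $d=1$. That (2) implies (3) is immediate. Theorem~\ref{thm:rigid} shows that (3) implies (1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
A finite set $\T$ of Wang tiles has a configuration of some positive size if and only if it admits a doubly periodic tiling of the plane. Gurevich and Koryakov proved that no algorithm decides the latter property~\cite{GK72}. By Theorem~\ref{thm:B}, it is equivalent to $K_\T$ having a $0$-positive multiple. This proves the first statement.

Suppose the least such multiple were bounded by a computable function of the crossing number. We may assume that the function is increasing. From the diagram of $K_\T$ we could then compute a bound on the size of the smallest configuration of $\T$, if there is one. Checking the finitely many candidates up to that size would decide the periodic tiling problem, which is impossible.
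\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Every submonoid $S\subset\Z_{\geq0}$ is generated by finitely many positive integers $s_1,\dots,s_k$, where $k=0$ is allowed. Take disjoint directed cycles of lengths $s_1,\dots,s_k$. Let the colors be their vertices and let the one-dimensional tiles be their edges, with $\inc_1$ and $\outc_1$ recording the tail and the head.

A configuration is a finite union of closed walks in this graph. So a configuration of size $m\geq1$ exists exactly when $m\in S$. Theorem~\ref{thm:B} with $d=1$ shows that $K_\T$ has the required properties.
\end{proof}

\end{document}
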